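\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{thm}[pro]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[pro]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[pro]{Remark}

\begin{document}
\title{SUPERRIGIDITY FOR EMBEDDINGS OF\\ LATTICE FACTORS INTO CROSSED PRODUCTS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in $G=PSp(n,1)$, $n\ge2$, or $G=F_4^{-20}$, and let a
discrete subgroup $\Lambda$ of $G$ act on an amenable tracial von Neumann algebra
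$\cl A$. We show that every embedding of $VN(\Gamma)$ into an amplification of
$\cl A\rtimes\Lambda$ comes from the action of $\Gamma$ on $\Lambda\backslash G$.
Nothing is assumed about the index, the relative commutant or the action. One
consequence is that, for any free ergodic measure preserving action of $\Gamma$
and any unital embedding of $VN(\Gamma)$ into $L^\infty(Y)\rtimes\Gamma$, the image
of $\Gamma$ normalizes a Cartan masa, with which it generates the factor.
\end{abstract}

\section{Introduction}\label{sec1}

A recurring question about a $II_1$ factor constructed from a group is how much
of the construction is intrinsic to the factor. Sinclair and Smith, \cite{SS},
approached it through the masas generated by prime elements of hyperbolic groups,
and showed that a unitary which almost normalizes such a masa is close to it.
Their inequality was later found to hold for every singular masa, \cite{SSWW}, so
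it cannot detect the group. Cartan masas retain much more. By a theorem of Popa
and Vaes, \cite{PV}, $L^\infty(Y)$ is the only Cartan masa of
$L^\infty(Y)\rtimes\Lambda$, up to unitary conjugacy, for every free ergodic
measure preserving action of a non-elementary hyperbolic group or a rank one
lattice. We are concerned with the other half of such a crossed product: where
can a copy of the group lie?

For isomorphisms of group factors this is Connes' rigidity problem. Cowling and
Haagerup, \cite{CH}, recovered $n$ from the factor of a lattice in $Sp(n,1)$. The
first groups determined by their factors were found in \cite{IPV}, and the first
with property (T) in \cite{CIOS}. Connes' conjecture fails for general Kazhdan
groups, \cite{Zh}, but the recent preprints \cite{O1,O2} prove it for Kazhdan
lattices, including those of rank one, and classify the bimodules of finite index.
Embeddings of arbitrary index have been classified for specially constructed
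factors, such as the generalized Bernoulli crossed products of \cite{PV2}. We
classify them when the source is the factor of any Kazhdan lattice $\Gamma$ of rank
one, and the target is any crossed product of an amenable algebra by a discrete
subgroup of the same Lie group (Theorem \ref{thm7.2}). This follows from a
necessary and sufficient condition which is valid for arbitrary coefficient
algebras (Theorem \ref{thm7.1}).

A homomorphism $\Gamma\to\cl U(\cl A\rtimes\Lambda)$ may be viewed as a random map
from $\Gamma$ to $\Lambda$ whose values at different points are noncommuting
observables. There are three difficulties in adapting the proof of Mostow rigidity
to it. The Fourier coefficients satisfy no moment condition, the map need not have
finite fibres, and its boundary values need not commute. The second section
contains definitions and the results that we quote. The third and fourth develop
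tools for uniformly bounded representations. These are used in the fifth to
overcome the first two difficulties: we construct a boundary map of finite energy,
and deduce that lengths are preserved with positive probability (Proposition
\ref{pro5.2}). In the sixth section we show that the boundary values commute, so
that they arise from a random element of $G$. The last section contains the main
theorems and their consequences for masas.

Several ideas are borrowed. The formulation by a map into $G$ follows Furman,
\cite{Fu}, and Bader, Furman and Sauer, \cite{BFS}, and the noncommutative couplings
are modelled on those of Ioana, Peterson and Ruth, \cite{IPR}. The representations
are Cowling's, \cite{ACD}. Uniform bounds near the trivial representation were
studied by Dooley, \cite{Do}, and the limiting cocycle by Nishikawa, \cite{Ni},
following Julg. Lemma \ref{lem4.2} is a version of the rescaling argument of Mok,
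Korevaar--Schoen and Shalom, \cite{Sh}, and the last step of Theorem \ref{thm6.6} is
Sullivan's ergodic argument, \cite{Su}. We know \cite{O1,O2} only through their
announced results, and make no use of them.

\section{Preliminaries}\label{sec2}

Von Neumann algebras, other than ultrapowers, have separable preduals. We write
$\lesssim$ for an inequality up to a constant.

Throughout, $G$ is $PSp(n,1)$, $n\ge2$, or $F_4^{-20}$. It is the isometry group of
$X=G/K$, with curvature normalized to range over $[-4,-1]$. Let $o$ be the base
point, $|g|=d(o,go)$, and let $(a_r)$ be the translations along a geodesic through
$o$. Balls of radius $r\ge1$ have volume comparable to $e^{Qr}$, where $Q=2m$ is
$4n+2$ or $22$. Thus $m$ is an integer and $m\ge5$. For a discrete subgroup
$\Lambda$, any such ball contains $ho$ for $\lesssim e^{Qr}$ elements
$h\in\Lambda$.

Let $S$ be the boundary of $X$, let $\nu$ be its $K$-invariant probability measure,
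and let $P_\xi$ be the stabilizer of $\xi\in S$. This group is amenable, and
$G=KP_\xi$. No lattice preserves a probability measure on $S$. We give $S$ its
Carnot metric $\varrho$, of diameter $1$, in which balls of radius $r\le1$ have
measure comparable to $r^Q$. The horizontal differential is $d_H$, iterated
horizontal derivatives are $\nabla^i$, and $H^a$ denotes the Sobolev spaces of
$\cl L=d_H^*d_H$. We use their interpolation and compact embedding properties, and
the Hardy and Poincar\'e inequalities, \cite{ACD,Fo,Je}. If $b_\xi$ is the Busemann
function vanishing at $o$, then $j_g(\xi)=\exp(-b_\xi(go))$ is the conformal factor
of $g^{-1}$. Moreover $d(g\nu)/d\nu=j_g^Q$, and
\begin{equation}\label{eq2.1}
\int j_g^s\,d\nu\lesssim e^{-s|g|}\qquad(0<s<m\text{ fixed}).
\end{equation}

A harmonic function $u$ on $X$ satisfies
\begin{equation}\label{eq2.2}
|du(o)|\lesssim e^k\int_K|du(\kappa a_ko)|\,d\kappa,\qquad k\ge1.
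\end{equation}
Indeed, the gradient estimate for the Poisson kernel of a ball bounds $|du(o)|$ by
the mean oscillation of $u$ on the sphere of radius $k$. The Poincar\'e inequality
on $S$ then gives (\ref{eq2.2}), since horizontal vectors are stretched by a
multiple of $\sinh k$.

We quote the following results.
\begin{itemize}
\item[(F1)] (Kostant, \cite{Ko}.) The nontrivial positive definite spherical
functions of $G$ are dominated by $\int j_g^2\,d\nu$. Hence $G$ has property (T)
and, in a unitary representation without invariant vectors, the average over
$\{|g|\le k\}$ has norm $\lesssim e^{-2k}$.
\item[(F2)] (Howe--Moore, Veech, \cite{Ve}.) In a continuous uniformly bounded
Hilbert space representation of $G$, a vector which is annihilated by all invariant
functionals has matrix coefficients vanishing at infinity. In particular, an ergodic
trace preserving action on a finite algebra remains ergodic on every noncompact
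closed subgroup.
\item[(F3)] (Cowling, \cite{ACD}.) For $s=0,1$, the representation
$\varpi_s(g)\vartheta=j_g^s\,(g^{-1})^*\vartheta$ on horizontal $1$-forms is
uniformly bounded on $H^{m-1-s}$.
\item[(F4)] (Raynaud, \cite{Ra}.) For a von Neumann algebra $\cl E$ and an
ultrafilter $\cl V$, there is a von Neumann algebra $\cl E_{\cl V}$, containing the
norm ultrapower, such that $L^p(\cl E)_{\cl V}=L^p(\cl E_{\cl V})$ for $p<\infty$.
These identifications preserve products, adjoints, positivity and the trace
functional on $L^1$.
\item[(F5)] (Uhlmann, \cite{Uh}.) For $0<\theta<1$, the quantity
$\Tr(\rho^\theta\rho'^{\,1-\theta})$ associated to two positive functionals does not
decrease when both are composed with a unital completely positive (u.c.p.) map.
\item[(F6)] (Bourdon, \cite{Bo}.) An embedding of $S$ into itself which preserves
cross ratios is given by an element of $G$.
\item[(F7)] (Popa--Vaes, \cite[Theorem 1.4, Lemma 2.4]{PV}.) Let $\Lambda<G$ be
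discrete, let $\cl M=\cl A\rtimes\Lambda$ be a tracial crossed product, and let
$\cl D\subseteq p\cl Mp$ be abelian. Either $p\langle\cl M,e_{\cl A}\rangle p$ has a
state which is central for the normalizer of $\cl D$, or there are a normal
$*$-homomorphism $\phi\colon\cl D\to\cl A$ and a nonzero partial isometry
$w\in p\cl M$ with $xw=w\phi(x)$ for $x\in\cl D$.
\end{itemize}

Fix a lattice $\Gamma<G$ and a discrete subgroup $\Lambda<G$. Let $D\subseteq G$ be
a Borel fundamental domain for $\Lambda\backslash G$. For $s\in\Gamma$ and $x\in D$,
define $c(s,x)\in\Lambda$ and $s\cdot x\in D$ by $s\cdot x=c(s,x)xs^{-1}$. Let
$\Lambda$ act on a tracial algebra $(\cl A,\tau)$, preserving $\tau$. Write
$\cl M=\cl A\rtimes\Lambda$, with canonical unitaries $u_h$, and
$\cl A^\infty=\cl A\ot B(\ell^2)$. We consider only corners of $\cl M$, since
amplifications are obtained on replacing $\cl A$ by $M_n(\cl A)$.

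\begin{defn}\label{defn2.1}
Let $v\colon\Gamma\to\cl U(p\cl Mp)$ be a homomorphism. We call $v$ {\it standard}
if, after conjugation by a partial isometry in $\cl M\ot B(\ell^2)$, its unit is a
projection $q\in\cl A^\infty$, and there is a spectral measure $Z$ on $D$ with
values in $q\cl A^\infty q$ such that
\begin{equation}\label{eq2.3}
v_sZ(\Omega)v_s^*=Z(s\cdot\Omega),\qquad
v_sZ(\{x\colon c(s,x)=h\})\in\cl A^\infty u_h.
\end{equation}
We call $v$ {\it tempered} if there is a u.c.p.\ map
$\Psi\colon C(S)\to p\langle\cl M,e_{\cl A}\rangle p$ with
$\Psi(f\circ s^{-1})=v_s\Psi(f)v_s^*$. $\hfill\square$
\end{defn}

The next estimate takes the place of counting the points of a fibre.

\begin{lem}\label{lem2.2}
Let $\alpha$ be a continuous trace preserving action of $G$ on a semifinite algebra
$(\cl N,\Tr)$ which admits an equivariant u.c.p.\ map $\Psi\colon C(S)\to\cl N$.
Then
\[
\iint_{K\times K}|\Tr(\alpha_{\kappa g\kappa'}(a)y)|\,d\kappa\,d\kappa'
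\lesssim e^{-Q|g|/4}\|a\|_4\|y\|_{4/3}.
\]
\end{lem}

\begin{proof}
We may assume that $a$ and $y$ are positive and of norm $1$. Composing the states
with densities $a^4$ and $y^{4/3}$ with $\Psi$ gives probability measures $\mu$ and
$\mu'$. By (F5), $\Tr(\alpha_g(a)y)\le\int d(g\mu)^{1/4}\,d\mu'^{\,3/4}$. The right
hand side is jointly concave in $(\mu,\mu')$, and both measures have $K$-average
$\nu$. So the double integral is at most $\int j_g^{Q/4}d\nu$, and (\ref{eq2.1})
applies.
\end{proof}

\section{Uniformly bounded representations}\label{sec3}

Property (T) prevents us from deforming the trivial representation through unitary
ones, and this section provides a substitute. Put $\pi_t(g)f=j_g^t\,f\circ g^{-1}$.
For $0<t\le1$, let $H_t$ be $H^{m-t}$ with the norm
\[
\|f\|_t^2=t\,|\textstyle\int f\,d\nu|^2+\|\cl L^{(m-t)/2}f\|_2^2.
\]
Let $V=H^m/\bb C$, with norm $\|\cl L^{m/2}f\|_2$ and representation $\pi_0$. We
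identify every $H_t$ with $H=\bb C\oplus V$ by
$f\mapsto(\sqrt t\int f,\ \cl L^{-t/2}(f-\int f))$.

\begin{pro}\label{pro3.1}
\begin{itemize}
\item[(i)] The norms of $\pi_t(g)$ on $H_t$ are bounded independently of $t$ and
$g$.
\item[(ii)] For each $g$, $\pi_t(g)\to1\oplus\pi_0(g)$ in norm as $t\to0$.
\item[(iii)] Each $\pi_0(g)$ is unitary modulo compact operators.
\end{itemize}
\end{pro}

\begin{proof}
(i) Let $\gamma=d_H\log j_{g^{-1}}$, let $\xi_0$ be the direction of $g^{-1}o$, and
write $\varrho$ for the distance to $\xi_0$. Put $r=|g|$. In nilpotent coordinates
centred at $\xi_0$, $j_{g^{-1}}=e^rJ(e^rx,e^{2r}z)/J(x,z)$, where
$J=((1+|x|^2)^2+|z|^2)^{-1/2}$. Near the antipode the same formula holds with $-r$
for $r$. Thus, uniformly in $g$,
\begin{equation}\label{eq3.1}
|\nabla^i\gamma|\lesssim\varrho^{-1-i}.
\end{equation}
Hardy's inequality states that $\|\varrho^{-a}f\|_2\lesssim\|f\|_{H^a}$ for
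$0\le a\le m-1$. With (\ref{eq3.1}), it shows that multiplication by $j_g^{i\theta}$
is bounded on $H^{m-1}$ and $H^{m-2}$, uniformly in $g$ and polynomially in
$\theta$. So Stein interpolation extends (F3), with a uniform bound, to $0\le s\le1$.
Since
\[
d_H\pi_t(g)f=\varpi_t(g)(d_Hf-t\gamma f),
\]
it suffices to prove, for $\|f\|_t=1$, that
\begin{equation}\label{eq3.2}
\|\gamma f\|_{H^{m-1-t}}\lesssim t^{-1},\qquad
|\textstyle\int\pi_t(g)f\,d\nu|\lesssim t^{-1/2}.
\end{equation}

Let $B_i$ be the closed ball of radius $e^{-i}$ about $\xi_0$. Let $c_i$, $n_i$ and
$e^{2i}o_i^2$ be the means over $B_i$ of $f$, $|f|$ and $|d_Hf|^2$ respectively.
Hardy's inequality gives $\sum_ie^{-2ti}o_i^2\lesssim1$, and Poincar\'e's gives
$n_i\lesssim|c_0|+\sum_{l\le i}o_l$. As $|c_0|\le t^{-1/2}$, convolution with the
sequence $(e^{-ti})$ yields
\begin{equation}\label{eq3.3}
\|(e^{-ti}n_i)\|_{\ell^2}\lesssim t^{-1},\qquad
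\|(e^{-ti}n_i)\|_{\ell^\infty}\lesssim t^{-1/2}.
\end{equation}
Take a partition of unity with $\chi_i$ supported in $B_i\setminus B_{i+2}$ and
$|\nabla^l\chi_i|\lesssim e^{li}$. For $a=m-2$ and $a=m-1$, Leibniz' rule,
(\ref{eq3.1}) and the same two inequalities give
\[
\Big\|\sum_i\gamma\chi_i(f-c_i)\Big\|_{H^a}\lesssim\|d_Hf\|_{H^a},\qquad
\Big\|\sum_i\lambda_i\gamma\chi_i\Big\|_{H^a}^2\lesssim
\sum_i|\lambda_i|^2e^{2(a+1-m)i}.
\]
Both are estimates for linear maps, so they interpolate to $a=m-1-t$. Taking
$\lambda_i=c_i$ and using (\ref{eq3.3}) proves the first half of (\ref{eq3.2}). For
the second, $\int\pi_t(g)f=\int fj_{g^{-1}}^{Q-t}$, and on $B_i\setminus B_{i+1}$ we
have $e^{-Qi}j_{g^{-1}}^{Q-t}\lesssim e^{-ti}e^{-(Q-t)|i-r|}$. Now use
(\ref{eq3.3}) again.

(ii) The scalar entry of $\pi_t(g)$ is $\int j_g^t\to1$, and the off-diagonal
entries are $O(\sqrt t)$. The remaining entry is the compression of
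$\cl L^{-t/2}\pi_t(g)\cl L^{t/2}$ to $V$, which is bounded and holomorphic for
complex $t$ near $0$.

(iii) Since $g$ is conformal and $Q=2m$, the forms
$\langle\cl L^m\pi_0(g)f,\pi_0(g)f'\rangle$ and $\langle\cl L^mf,f'\rangle$ have the
same top order terms. Their difference is bounded on $H^m\times H^{m-1}$, and so is
compact on $V$.
\end{proof}

\section{Harmonic cocycles}\label{sec4}

Fix a torsion free cocompact lattice $\Gamma_0<G$ and a free ultrafilter $\cl V$ on
$\bb N$. A {\it harmonic cocycle} for a representation $\Pi$ of $\Gamma_0$ on a
Hilbert space $\cl H$ is a harmonic map $b\colon X\to\cl H$ such that
$b(sx)-\Pi(s)b(x)$ is independent of $x$ for each $s\in\Gamma_0$. Here we construct
such maps in ultraproducts, and restrict the values of their differentials.

\begin{lem}\label{lem4.1}
A harmonic cocycle for a unitary representation is constant.
\end{lem}

\begin{proof}
By property (T), the associated affine action fixes a vector $\eta$. Then
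$\|b-\eta\|^2$ is a function on a compact manifold with Laplacian $2\|db\|^2$.
\end{proof}

Let $Y_i$ be an orthonormal basis of infinitesimal translations at $o$. A smooth
$K$-fixed vector $\zeta$ in a representation of $G$ defines a map
$go\mapsto\Pi(g)\zeta$ on $X$. Its differential and Laplacian at $o$ are
$d\zeta=(Y_i\zeta)_i$ and $\Delta\zeta=\sum Y_i^2\zeta$. The operator $e^{s\Delta}$
is averaging against the heat kernel.

\begin{lem}\label{lem4.2}
Let $\Pi_n$ be continuous Hilbert space representations of $G$ with a common bound
and no nonzero invariant vectors. Let $\zeta_n^0$ be vectors, with norms bounded
above and below, such that $\|\Pi_n(g)\zeta_n^0-\zeta_n^0\|\to0$ for each $g$. There
are $K$-biinvariant probability measures $\mu_n$ such that
$\zeta_n=e^\Delta\Pi_n(\mu_n)\zeta_n^0$ satisfies
\[
\|\zeta_n-\zeta_n^0\|\to0,\qquad\|\Delta\zeta_n\|/\|d\zeta_n\|\to0,
\]
and $b(go)=\big((\Pi_n(g)\zeta_n-\zeta_n)/\|d\zeta_n\|\big)_{\cl V}$ is a harmonic
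cocycle with $\|db(o)\|=1$.
\end{lem}

\begin{proof}
Let $\zeta$ be smooth and $K$-fixed, and let $u_s$ be the map on $X$ defined by
$e^{s\Delta}\zeta$. Then
\[
e^{T\Delta}(\|u_0\|^2)-\|u_T\|^2=2\int_0^Te^{(T-s)\Delta}(\|du_s\|^2)\,ds.
\]
Since $\|du_s\|$ is everywhere comparable to its value at $o$, we obtain
$\int_0^\infty\|de^{s\Delta}\zeta\|^2ds\lesssim\|\zeta\|^2$. Apply this to a
$K$-fixed vector $\zeta'$ of the contragredient representation. From
$\langle e^{T\Delta}\zeta-\zeta,\zeta'\rangle
=-\int_0^T\langle d\zeta,de^{s\Delta}\zeta'\rangle\,ds$ it follows that
$\|e^{T\Delta}\zeta-\zeta\|\lesssim\sqrt T\|d\zeta\|$. So, for $T\ge1$, the operator
$A=T^{-1}\int_1^{T+1}e^{s\Delta}ds$ satisfies
\begin{equation}\label{eq4.1}
\|A\zeta-\zeta\|\lesssim\sqrt T\|d\zeta\|,\qquad
\Delta A\zeta=e^\Delta\zeta''\ \text{ with }\ \|\zeta''\|\lesssim\|d\zeta\|/\sqrt T.
\end{equation}

Take $\zeta=e^\Delta\zeta_n^0$, for which $d\zeta$ and $\zeta-\zeta_n^0$ tend to $0$.
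Choose $T=T_n\to\infty$ with $\sqrt T\|d\zeta\|\to0$. If each application of $A$ at
least halved the norm of the differential, then $A^j\zeta$ would converge to an
invariant vector within $O(\sqrt T\|d\zeta\|)$ of $\zeta$. For large $n$ this is
impossible. Let $\zeta_n=A^j\zeta$, where $j$ is least with
$\|dA^j\zeta\|>\|dA^{j-1}\zeta\|/2$. Both limits follow from (\ref{eq4.1}).

The maps defining $b$ are uniformly Lipschitz and, by (\ref{eq4.1}), their
Laplacians tend to $0$ with all derivatives. Interior estimates then bound all their
derivatives on compact sets, so we may differentiate through the ultralimit.
\end{proof}

The following lemma removes the need for moment conditions. By (\ref{eq2.2}),
harmonic cocycles vanish if matrix coefficients are $o(e^{-k})$ on average. For
vectors which concentrate on projections of small trace, (F1) gives only
$O(e^{-k})$, and the first part of the proof supplies the missing factor.

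\begin{lem}\label{lem4.3}
Let $\alpha$ be an ergodic trace preserving action of $\Gamma_0$ on a tracial
algebra $\cl B$. Let $\Pi_n$ be representations of $\Gamma_0$, with a common bound,
on separable right Hilbert $\cl B$-modules, such that
$\Pi_n(s)(\eta x)=(\Pi_n(s)\eta)\alpha_s(x)$. If $\eta=(\eta_n)$ is a value of the
differential of a harmonic cocycle $b$ for the ultraproduct $\Pi$, then
$\lim_{\cl V}\|\eta_nx_n\|=0$ for every bounded sequence in $\cl B$ with
$\lim_{\cl V}\|x_n\|_2=0$. The same holds for left modules.
\end{lem}

\begin{proof}
Adding copies of $L^2(\cl B)$, we may take each module to be $L^2(\cl E)p_0$, where
$\cl E=\cl B\ot B(\ell^2)$ and $p_0=1\otimes e_{11}$. By (F4), $\Pi$ acts on
$L^2(\cl E_{\cl V})p_0$ by $\Pi(s)\eta=x_s\alpha_s(\eta)$, where the
$x_s\in\cl E_{\cl V}$ form a cocycle and $\|x_s^{\pm1}\|\le C$. Let $\Omega$ be
$p_0$ regarded as a vector, and let $r\in\cl E_{\cl V}$ be its support. The
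conclusion holds for all vectors in the closure of $\cl E_{\cl V}\Omega$. Right
multiplication by $1-r$ commutes with $\Pi$, so it suffices to assume that $br=0$ and
to prove that $b$ is constant.

We first show that $h\eta=0$ whenever $h\in L^2(\cl E_{\cl V})_+$ satisfies
\begin{equation}\label{eq4.2}
x_s^*hx_s=\alpha_s(h),\qquad s\in\Gamma_0.
\end{equation}
The polar decompositions $h^{1/2}x_s=w_s\alpha_s(h^{1/2})$ define a cocycle of
partial isometries whose final projection is the support of $h$. The elements
$w_s\alpha_s(h)w_s^*=h^{1/2}x_sx_s^*h^{1/2}$ lie between $C^{-2}h$ and $C^2h$. So does
the element $h_0$ of least norm in their closed convex hull, and
$w_s\alpha_s(h_0)w_s^*=h_0$. Write $h^{1/2}=h_0^{1/2}y$, with $y$ bounded and in the
corner which supports $h$. Cancelling $h_0^{1/2}$ gives $yx_s=w_s\alpha_s(y)$. Thus
$yb$ is a harmonic cocycle for the unitary representation $w_s\alpha_s(\cdot)$. By
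Lemma \ref{lem4.1}, $y\eta=0$, and hence $h\eta=0$.

Now let $\eta'$ be any vector. Factor $\eta$ and $\eta'$ as products of two elements
of $L^4$, the right factors being $|\eta|^{1/2}$ and $|\eta'|^{1/2}$. The
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq4.3}
|\langle\Pi(s)\eta,\eta'\rangle|^2\le
\big\langle\alpha_s(|\eta|),|\eta'|\big\rangle\,
\big\langle x_s\alpha_s(|\eta^*|)x_s^*,|\eta'^*|\big\rangle.
\end{equation}
Both factors are nonnegative. Their averages over $\{s\in\Gamma_0\colon|s|\le k\}$
are therefore dominated by averages, over balls of radius $k+O(1)$, of coefficients
of the representations induced to $G$.

By ergodicity and property (T), the only $\alpha$-invariant vectors of
$L^2(\cl B)_{\cl V}$ are multiples of $\Omega$. As $|\eta|\perp\Omega$, the first
factor has average $O(e^{-2k})$ by (F1). The second factor is a coefficient of the
uniformly bounded representation $x_s\alpha_s(\cdot)x_s^*$ on $L^2(\cl E_{\cl V})$.
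Its invariant functionals are the solutions of (\ref{eq4.2}), and they are spanned
by positive ones because the mean ergodic projection preserves positivity. They all
annihilate $|\eta^*|$, so the second factor has average $o(1)$ by (F2).

Hence $|\langle\Pi(s)\eta,\eta'\rangle|$ has average $o(e^{-k})$, and this average is
always $\lesssim e^{-k}\|\eta\|\|\eta'\|$. Integrating over a compact fundamental
domain, we find that the differential of $u=\langle b,\eta'\rangle$ has average
modulus $o(e^{-k})$ on balls of radius $k$. By (\ref{eq2.2}), applied at each point,
$u$ is constant. The statement for left modules follows on passing to
$\cl B^{\rm op}$.
\end{proof}

\section{Boundary maps of finite energy}\label{sec5}

In this section and the next we treat irreducible homomorphisms. To allow for a
later disintegration, we work with algebras slightly more general than crossed
products.

Let $\cl Q$ be tracial. A subalgebra $\cl B_0\subseteq\cl Q\ot VN(\Lambda)$ is
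{\it graded} if it contains the Fourier components $x_h\in\cl Q\otimes u_h$ of its
elements. Let $\rho$ be the right regular representation, $\beta_h=\Ad\rho_h$, let
$e$ be the projection onto $\delta_1\in\ell^2(\Lambda)$, and put $e_h=\beta_h(e)$.
Let $\cl N_0\subseteq\cl Q\ot B(\ell^2\Lambda)$ be generated by $\cl B_0$ and the
$e_h$. Its $\beta$-fixed algebra is $\cl B_0$. Also $exe_h=ex_h$, and $x\mapsto ex$
identifies $L^2(\cl B_0)$ with $eL^2(\cl N_0,\Tr)$. A crossed product $\cl M$ is
graded by $au_h\mapsto au_h\otimes u_h$, and then
$\cl N_0=\langle\cl M,e_{\cl A}\rangle$.

{\it Until the end of Section \ref{sec6}, $v\colon\Gamma\to\cl U(p\cl B_0p)$ is a
homomorphism with $v(\Gamma)'\cap p\cl B_0p=\bb Cp\ne0$, for which there is an
equivariant u.c.p.\ map $C(S)\to p\cl N_0p$.}

Put $\cl B=L^\infty(G/\Gamma)\ot\cl B_0$ and
$\cl N_1=L^\infty(G/\Gamma)\ot\cl N_0$. The action of $G$ on $p\cl N_1p$ induced from
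$\Ad v$ has the form $\alpha_g=\Ad w_g\circ\sigma_g$, where $\sigma$ is translation
on $G/\Gamma$ and $w_g\in\cl U(p\cl Bp)$ is a cocycle. It commutes with $\beta$, is
ergodic on $p\cl Bp$, and satisfies the hypothesis of Lemma \ref{lem2.2}. Define
measures of mass $\tau(p)$ on $\Lambda$ by
\[
\lambda_g(h)=\|(w_g)_h\|_2^2=\Tr(e\,\alpha_g(pe_hp)),\qquad
\bar\lambda_k=\iint\lambda_{\kappa a_k\kappa'}\,d\kappa\,d\kappa'.
\]
Applying Lemma \ref{lem2.2} to the compression of $e[r]=\sum_{|h|<r}e_h$ gives
\begin{equation}\label{eq5.1}
\bar\lambda_k(|h|<r)\lesssim e^{Q(r-k)/4}.
\end{equation}
So lengths are seldom shortened. Our aim is to show that they are not always
lengthened.

\begin{pro}\label{pro5.1}
There is a $\beta$-equivariant, $\alpha(K)$-invariant u.c.p.\ map
$\Phi\colon C(S)\to p\cl N_1p$ such that $go\mapsto\alpha_g\circ\Phi$ is harmonic and
nonconstant. Its derivatives $T_i=Y_i\Phi$ are completely bounded, and
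$f\mapsto eT_i(f)$ is a Hilbert--Schmidt operator from $V$ to $L^2(\cl N_1)$.
\end{pro}

\begin{proof}
Let $\check\pi_t$ be the contragredient of $\pi_t$ on $H^*=\bb C\iota\oplus V^*$,
where $\iota$ is the functional $\sqrt t\int f\,d\nu$. Define $W_t$ on
$L^2(\cl B)\otimes H^*$ by $W_t(x_h\otimes\mu)=x_h\otimes\check\pi_t(h)\mu$. By
Proposition \ref{pro3.1}, the $W_t^{\pm1}$ are uniformly bounded. For $x\in\cl B$,
let $R(x)$ be right multiplication and let $L_t(x)=W_t(x\otimes1)W_t^{-1}$. These
commute, since $L_t(x_h)=x_h\otimes\check\pi_t(h)$. Then
\[
\Pi_t(g)=L_t(w_g)R(w_g^*)\sigma_g
\]
is a representation of $G$ on the range of $L_t(p)R(p)$, with a bound independent of
$t$.

The coefficients of $\Pi_t$ obtained from elementary tensors in $\cl B\otimes H^*$
are bounded by multiples of $(\sum_h|\phi(h)|^2\lambda_g(h))^{1/2}$, where $\phi$ is a
coefficient of $\check\pi_t$. By (\ref{eq2.1}), $\phi$ vanishes at infinity, so
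(\ref{eq5.1}) shows that $\Pi_t$ has no invariant vectors. Put
$\zeta_t^0=L_t(p)R(p)(1\otimes\iota)$. For every $g$,
$\Pi_t(g)\zeta_t^0=R(w_g^*)W_t(w_g\otimes\iota)\to p\otimes\iota$ as $t\to0$. Along a
sequence $t_n\to0$, Lemma \ref{lem4.2} now gives vectors $\zeta_n$ and a harmonic
cocycle $b$.

We claim that $db$ takes values in the closed span $\cl S$ of the vectors
$(x_n\otimes\mu)_{\cl V}$ with $\mu\in V^*$ fixed. Let $L$ be the ultraproduct of the
$L_{t_n}$. Let $\cl R$ be the space of vectors $(\eta_n)$ such that
$L_{t_n}(x_n)\eta_n\to0$ along $\cl V$ whenever $(x_n)$ is bounded and
$\|x_n\|_2\to0$ along $\cl V$. It is invariant under $L(\cl B)$, $R(\cl B)$ and
$\sigma$, and on $\cl R$ the map $L$ is strongly continuous on bounded sets. Lemma
\ref{lem4.3} applies to the representations $W_t^{-1}\Pi_tW_t$ on left
$p\cl Bp$-modules, ergodicity for $\Gamma_0$ being given by (F2). Hence $db$ takes
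values in $\cl R$.

Let $F$ be the projection onto $\cl S^\perp$, which commutes with $R(\cl B)$ and
$\sigma$. If $x\in\cl B$ has finitely many Fourier components, then parts (ii) and
(iii) of Proposition \ref{pro3.1} give
\[
\langle FL(x)\eta,\eta'\rangle=\langle F\eta,L(x^*)\eta'\rangle.
\]
For $\eta,\eta'\in\cl R$ this extends to all $x$ by Kaplansky's theorem. So the
seminorm $\|F\eta\|$ is invariant for the ultraproduct representation on $\cl R$, and
Lemma \ref{lem4.1} proves the claim.

Regard $\eta\in L^2(\cl B)\otimes H^*$ as a Hilbert--Schmidt map
$H_t\to L^2(\cl B)$. Say that it {\it represents} a map
$\Phi'\colon C^\infty(S)\to\cl N_1$, which intertwines $\pi_t|_\Lambda$ with $\beta$,
if $e\Phi'(f)=e\eta(f)$. In that case $L_t(x)R(y)\eta$ represents $x\Phi'(\cdot)y$,
and so $\Pi_t$ corresponds to $\alpha$. The vector $t^{-1/2}\zeta_t^0$ represents the
completely positive contraction
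\[
f\longmapsto\sum_h\Big(\int\pi_t(h^{-1})f\,d\nu\Big)pe_hp.
\]
Thus $t_n^{-1/2}\zeta_n$ represents an $\alpha$-average $\Phi_n$ of this map. Because
of the factor $e^\Delta$, the derivatives of $\Phi_n$ of each order are uniformly
completely bounded. In particular $\|(d\zeta_n)(f)\|_2\lesssim\sqrt{t_n}$ for each
eigenfunction $f$ of $\cl L$. Since $db(o)$ is nonzero and lies in $\cl S$, there is
such an $f$, of mean zero, with
$\lim_{\cl V}\|(d\zeta_n)(f)\|_2/\|d\zeta_n\|>0$. Consequently
\begin{equation}\label{eq5.2}
\lim_{\cl V}t_n^{-1/2}\|d\zeta_n\|<\infty,\qquad
\lim_{\cl V}t_n^{-1/2}\|\Delta\zeta_n\|=0.
\end{equation}
Let $\Phi$ be the pointwise weak$^*$ limit of $\Phi_n$. It is $\beta$-equivariant,
and unital since $\zeta_n\to p\otimes\iota$. Harmonicity and the Hilbert--Schmidt
property follow from (\ref{eq5.2}).

Suppose finally that $\Phi$ is $\alpha$-invariant, so that it takes values in
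$v(\Gamma)'\cap p\cl N_0p$. Let $\cl P$ be generated, on
$\cl H_0=pL^2(\cl Q\ot VN(\Lambda))$, by $v(\Gamma)$ and the right action of $\cl Q$.
The minimal Stinespring space $\cl K\supseteq\cl H_0$ of $\Phi$ carries a covariant
representation $(\varkappa,\rho)$ of $(C(S),\Lambda)$ and a commuting normal
representation of $\cl P$. The latter is contained in a multiple of $\cl H_0$. Our
hypothesis therefore gives a $\Gamma$-equivariant u.c.p.\ map
$\Psi\colon C(S)\to B(\cl K)$ whose range commutes with $\cl Q$.

As $\Lambda$ acts amenably on $S$, there are continuous maps
$\xi\mapsto m_i(\xi,\cdot)\in{\rm Prob}(\Lambda)$ which are asymptotically equivariant,
uniformly in $\xi$. The isometries
\[
U_i\eta=\sum_h\rho_h^{-1}\varkappa(m_i(\cdot,h)^{1/2})\eta\otimes\delta_h
\in\cl K\otimes\ell^2(\Lambda)
\]
intertwine $\cl P$, and asymptotically intertwine $\rho$ with translation on
$\ell^2(\Lambda)$. So they asymptotically intertwine the right actions of
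$\cl Q\otimes\bb C\Lambda$. If $x$ is a contraction in this algebra close to $v_s$ in
$\|\cdot\|_2$, then $v_sU_ip$ is close to $(U_ip)x$ for large $i$. Since the action
of $x$ commutes with $\Psi(f)\otimes1$, a limit $\mu$ of the states
$\langle(\Psi(\cdot)\otimes1)U_ip,U_ip\rangle/\tau(p)$ satisfies $s\mu\le\mu$ for all
$s\in\Gamma$. Thus $\mu$ is a $\Gamma$-invariant probability measure on $S$, a
contradiction.
\end{proof}

\begin{pro}\label{pro5.2}
There are $r,c>0$ such that $\bar\lambda_k(k-r\le|h|\le k+r)\ge c$ for all large $k$.
\end{pro}

\begin{proof}
Let $T$ be one of the $T_i$ and fix $f\in C^\infty(S)$. We decompose $T(f)$ by scale.
For each integer $l\ge0$, choose a maximal $e^{-l}$-separated subset of $S$. For each
of its points $\xi$, choose $\chi_{\xi,l}$ equal to $1$ on the ball of radius
$2e^{-l}$ about $\xi$, supported in a ball of comparable radius, and with
$|\nabla^i\chi_{\xi,l}|\lesssim e^{il}$. Let $\xi_h$ be the direction of $ho$. For
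$|h|\ge l$ put $f_{h,l}=(f-f(\xi))\chi_{\xi,l}$, where $\xi$ is a point of the $l$th
set nearest to $\xi_h$, and for $|h|<l$ put $f_{h,l}=0$.

Group the terms of $\sum_he_hT(f_{h,l})$ according to $\xi$. The sum becomes a row of
orthogonal projections times the image under $T$ of a column of functions with
bounded overlap, so its norm is $\lesssim e^{-l}$. For $l=0$ it equals $T(f)$, since
$T(1)=0$. Hence
\[
T(f)=\sum_{l\ge0}A_l,\qquad A_l=\sum_he_hT(f_{h,l}-f_{h,l+1}),\qquad
\|A_l\|\lesssim e^{-l}.
\]
We claim that, for a bounded function $\vp(r)$ tending to $0$ at infinity,
\begin{equation}\label{eq5.3}
\|(1-e[l+r])A_l\|_2^2\le\vp(r)e^{(Q-2)l},\qquad r\ge0.
\end{equation}
When $r=0$ this is a bound for $A_l$ itself.

Put $\psi_h=e^l(f_{h,l}-f_{h,l+1})\circ h$. By equivariance,
$\|e_hA_l\|_2=e^{-l}\|eT(\psi_h)\|_2$. Suppose that $l+i\le|h|<l+i+1$, and write
$h=g_1g_2$, where $g_1o$ is the point of $[o,ho]$ at distance $l$ from $o$. The
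functions $e^l(f_{h,l}-f_{h,l+1})\circ g_1$ form a bounded subset of $C^\infty(S)$
and, when $i\ge1$, each is constant on a ball of fixed radius about the direction of
$g_2o$. So, modulo a constant, $\psi_h$ is supported within $O(e^{-i})$ of the
direction of $g_2^{-1}o$, and $|\nabla^a\psi_h|\lesssim e^{ai}$. Since
$d(h^{-1}o,g_2^{-1}o)=l$, these supports have overlap $\lesssim e^{Ql}$ for fixed $i$.
Summing over such $h$,
\[
\Big\|\sum c_h\psi_h\Big\|_{H^{m\pm1}/\bb C}^2\lesssim e^{Ql}e^{\pm2i}\sum|c_h|^2.
\]
The sums for different $i$ are therefore almost orthogonal in $V$. It follows that
$(c_h)\mapsto\sum_{|h|\ge l+r}c_h\psi_h$ has norm $\lesssim e^{Ql/2}$ from $\ell^2$ to
$V$, and norm $\lesssim e^{Ql/2-r}$ into $H^{m-1}/\bb C$. Now $eT$ is a
Hilbert--Schmidt limit of finite rank operators which are continuous on
$H^{m-1}/\bb C$, and (\ref{eq5.3}) follows. With the bound on $\|A_l\|$, it gives
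\begin{equation}\label{eq5.4}
\|(1-e[l+r])A_l\|_4\lesssim\vp(r)^{1/4}e^{(Q/4-1)l}.
\end{equation}

By Proposition \ref{pro5.1}, we may choose $f$ and $a\in\cl N_1$ so that the harmonic
function $u(go)=\Tr(e\alpha_g(\Phi(f))a)$ has $du(o)\ne0$. We estimate the right hand
side of (\ref{eq2.2}) by averaging $|\Tr(e\alpha_g(pA_l)a)|$ over $g\in Ka_kK$. Fix
$r_0\ge1$. The terms with $l>k+r_0$ contribute $\lesssim e^{-k-r_0}$. So do those with
$l<k-r_0$, by Lemma \ref{lem2.2} and (\ref{eq5.4}), since $Q/4-1\ge1$. In the
remaining terms, the part $(1-e[l+r])A_l$ is estimated in the same way, while
\[
|\Tr(e\alpha_g(pe[l+r]A_l)a)|\le\|ew_ge[l+r]\|_2\|A_l\|\|ae\|_2
\lesssim e^{-l}\lambda_g(|h|<l+r)^{1/2}.
\]
Altogether,
\[
1\lesssim e^{-r_0}+e^{Qr_0}\big(\vp(r)^{1/4}+\bar\lambda_k(|h|<k+r_0+r)^{1/2}\big).
\]
Choose $r_0$ large, then $r$ large, and combine the result with (\ref{eq5.1}).
\end{proof}

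\section{Commutativity of the boundary values}\label{sec6}

We now induce $\beta$ from $\Lambda$ to $G$. This gives a semifinite algebra $\cl N$
of functions $G\to p\cl N_1p$, with commuting trace preserving actions $\alpha$ and
$\beta$ of $G$, and there is still an $\alpha$-equivariant u.c.p.\ map
$C(S)\to\cl N$. The fixed algebra of $\beta$ is $p\cl Bp$. By (F2), an element fixed
by $\beta(G)$ and by a noncompact closed subgroup under $\alpha$ is a scalar; we refer
to this as ergodicity.

For $\phi\in L^\infty(X)$, let $E(\phi)(g)=\sum_h\phi(gho)pe_hp$. Normalize the trace
so that $\Tr E(\phi)=\int\phi$. Fix a continuous, compactly supported,
$K$-biinvariant probability density $\psi_0$ on $G$, and define
\[
E_{go}=\int\psi_0(g')\,\alpha_{gg'}\circ E\,dg',\qquad
\delta=E_o(\psi_0),\qquad\omega=\Tr(\delta\,\cdot).
\]
The maps $E_x$ are u.c.p., $\beta$-equivariant and uniformly norm continuous in $x$.
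The state $\omega$ is invariant under $\alpha(K)$ and $\beta(K)$. After a change of
$r$ and $c$, Proposition \ref{pro5.2} says that
\begin{equation}\label{eq6.1}
\omega\big(E_x(1_{\{|d(o,\cdot)-d(o,x)|\le r\}})\big)\ge c
\quad\text{when $d(o,x)$ is large.}
\end{equation}

A nonnegative function on $G$ tends to $0$ {\it in the mean} if its averages over the
balls $\{|g|\le k\}$ do. An example is $g\mapsto\varrho(g\xi,g\xi')$.

\begin{lem}\label{lem6.1}
Let $a\in\cl N$ be fixed by $\alpha(P_\xi)$. If $\omega(\beta_g(a^*a))\to0$ in the
mean, then $a=0$. The same is true with $\alpha$ and $\beta$ interchanged.
\end{lem}

\begin{proof}
Let $\delta_k^\alpha$ be the average of $\alpha_g(\delta)$ over $\{|g|\le k\}$, and
put $q_k=E_o(1_{\{d(o,\cdot)\le k+r\}})$. Let $\delta_k^\beta$ be the average of
$\beta_g(\delta)$ over a ball of radius $k+O(1)$, large enough that
$q_k\lesssim e^{Qk}\delta_k^\beta$. Lemma \ref{lem2.2} gives
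$\|\delta_k^\alpha\|_{4/3}\lesssim e^{-Qk/4}$. For $0\le x\le1$ and large $k$, we
insert $1=x+(1-x)$ and use (\ref{eq6.1}) and H\"older's inequality to obtain
\begin{align}
1\lesssim\|q_k^{1/2}(\delta_k^\alpha)^{1/2}\|_2
&\le\|x(\delta_k^\alpha)^{1/2}\|_2
+\|q_k^{1/2}(1-x)\|_8\|\delta_k^\alpha\|_{4/3}^{1/2}\nonumber\\
&\lesssim\Tr(\delta_k^\alpha x)^{1/2}+\Tr(\delta_k^\beta(1-x))^{1/8}.\label{eq6.2}
\end{align}

The elements $a$ in the first assertion form a closed left ideal of
$\cl N^{\alpha(P_\xi)}$, which is $\beta$-invariant. By ergodicity, if it is nonzero
then it is weakly dense, and so contains positive contractions $1-x$ with
$\omega(x)$ arbitrarily small. Since $G=KP_\xi$, we have
$\Tr(\delta_k^\alpha x)=\omega(x)$, and this contradicts (\ref{eq6.2}).

The same argument proves the second assertion, once we know that an element $a$ fixed
by $\alpha(G)$ and $\beta(P_\xi)$ is a scalar. For such an element, $\beta_g(a)$
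depends $*$-strongly continuously on $g\xi\in S$. The first assertion then applies to
$a-\beta_g(a)$, so $a$ is $\beta$-invariant and hence scalar.
\end{proof}

Let $C$ be the cone of functions $z=re^{b_\xi}$ on $X$, with $r>0$ and $\xi\in S$. We
call $\xi$ the base point of $z$, and regard functions on $S$ as functions on $C$.
The group $G$ acts transitively on $C$ and preserves
\[
\langle z,z'\rangle=\inf_xz(x)z'(x)=z(o)z'(o)e^{-2(\xi|\xi')_o},
\]
which is smooth where the base points differ. Adjoining the functions
$re^{d(\cdot,x)}$ gives a space $\overline C\cong(X\cup S)\times(0,\infty)$. The
pairing extends continuously to $\overline C\times C$, with
$\langle re^{d(\cdot,x)},z'\rangle=rz'(x)$.

\begin{lem}\label{lem6.2}
There are normal unital $*$-homomorphisms $\Phi_z\colon L^\infty(C)\to\cl N$,
$z\in C$, such that
\begin{equation}\label{eq6.3}
\alpha_g\Phi_z=\Phi_{gz},\qquad\beta_g\Phi_z(\phi)=\Phi_z(\phi\circ g^{-1}),\qquad
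\Phi_{rz}(\phi)=\Phi_z(\phi(r\,\cdot)).
\end{equation}
\end{lem}

\begin{proof}
Let $(x_k)_{k\ge0}$ be a geodesic ray to the base point $\xi$ of $z$, and let LIM be a
translation invariant mean on $[0,\infty)$. For $\phi\in C_0(\overline C)$ define
\begin{equation}\label{eq6.4}
\Phi_z^0(\phi)=\mathop{\rm LIM}_k\,
E_{x_k}\big(x\mapsto\phi(z(x_k)e^{d(\cdot,x)})\big).
\end{equation}
Two rays to $\xi$ converge to each other after a shift of parameter, so this does not
depend on the ray, and it satisfies (\ref{eq6.3}). As $z(x_k)\to0$, it depends only
on $\phi|_C$. It is nonzero by (\ref{eq6.1}). Its total mass is a scalar, by
ergodicity, and we divide by this scalar. Equivariance under the transitive action of
$G$ shows that $\Phi_z^0$ extends normally to $L^\infty(C)$.

For $f\in C(S)$, the positive element $a=\Phi_z^0(|f|^2)-|\Phi_z^0(f)|^2$ is fixed by
$\alpha(P_\xi)$. Since $\omega\circ\Phi_z^0=\nu$ on $C(S)$,
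\[
\omega(\beta_g(a))\le\inf_{\lambda\in\bb C}\int|f\circ g^{-1}-\lambda|^2d\nu\to0
\quad\text{as }g\to\infty.
\]
By Lemma \ref{lem6.1}, $a=0$. So $L^\infty(S)$ lies in the multiplicative domain of
$\Phi_z^0$.

It remains to correct the radial variable $n(w)=w(o)$. Fix $z$. Let $\cl F_\theta$
consist of those $x\in\cl N$ which commute with $\Phi_z^0(L^\infty(S))$ and satisfy
\[
\beta_g(x)=\Phi_z^0\big((n\circ g^{-1}/n)^{i\theta}\big)x\ \ (g\in G),\qquad
\alpha_g(x)=r^{i\theta}x\ \text{ whenever }gz=rz.
\]
Then $\cl F_0=\bb C$, $\cl F_\theta^*=\cl F_{-\theta}$ and
$\cl F_\theta\cl F_{\theta'}\subseteq\cl F_{\theta+\theta'}$. Also
$\Phi_z^0(n^{i\theta})\in\cl F_\theta$ is continuous in $\theta$ and nonzero near $0$.
So every $\cl F_\theta$ is spanned by a unitary, and these unitaries form a locally
trivial central extension of $\bb R$ by the circle. Such an extension splits, giving a
one-parameter group $y_\theta\in\cl F_\theta$. Define
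$\Phi_z(fn^{i\theta})=\Phi_z^0(f)y_\theta$ for $f\in C(S)$, and
$\Phi_{gz}=\alpha_g\Phi_z$. These maps have the required properties.
\end{proof}

The scalars $\Phi_z^0(n^{i\theta})y_\theta^*$ form a continuous positive definite
function of $\theta$. By Bochner's theorem there is a probability measure $\mu$ on
$(0,\infty)$ with
\begin{equation}\label{eq6.5}
\Phi_z^0=\int\Phi_{rz}\,d\mu(r),\qquad z\in C.
\end{equation}

Let $B(z,z')=\Phi_z(\langle\,\cdot\,,z'\rangle)$, a nonsingular positive operator
affiliated with $\cl N$. It is homogeneous of degree one in each variable, and
$\alpha_g\beta_{g'}B(z,z')=B(gz,g'z')$. For fixed $z$ these operators commute and
generate the range of $\Phi_z$. We next show that they commute for fixed $z'$. Let
$q_z$ be the function $w\mapsto\langle z,w\rangle/w(o)$ on $S$, and let $y$ always
denote the base point of $z'$.

\begin{lem}\label{lem6.3}
There are $\alpha$-equivariant normal unital $*$-homomorphisms
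$\Psi_y\colon L^\infty(S)\to\cl N$ with $\beta_g\Psi_y=\Psi_{gy}$, and nonsingular
positive operators $\Theta(z')$ commuting with the range of $\Psi_y$, such that
\begin{equation}\label{eq6.6}
B(z,z')=\Psi_y(q_z)\Theta(z').
\end{equation}
\end{lem}

\begin{proof}
Averaging an $\alpha$-equivariant u.c.p.\ map $C(S)\to\cl N$ over the amenable group
$\beta(P_y)$, and translating, gives the $\Psi_y$. They are multiplicative by the
argument in Lemma \ref{lem6.2}, now using the second half of Lemma \ref{lem6.1}.
Consider
\[
a(z_1,z_2)=\big|B(z_1,z')^{i\theta}B(z_2,z')^{-i\theta}
-\Psi_y(q_{z_1}/q_{z_2})^{i\theta}\big|.
\]
This is fixed by $\beta(P_y)$, depends only on the base points of $z_1$ and $z_2$, and
satisfies $\alpha_g(a(z_1,z_2))=a(gz_1,gz_2)$. By continuity of $\alpha|_K$,
$\omega(a(z_1,z_2)^2)\to0$ as the base points approach each other. Lemma
\ref{lem6.1} shows that $a(z_1,z_2)=0$.

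Thus the product of the one-parameter groups $\Psi_y(q_{z_1}/q_{z_2})^{i\theta}$ and
$B(z_2,z')^{i\theta}$ is again a one-parameter group, so they commute. As $z_1$ varies,
the ratios $q_{z_1}/q_{z_2}$ generate $L^\infty(S)$. Hence
$\Theta(z')=\Psi_y(q_z)^{-1}B(z,z')$ is well defined, independent of $z$, and
commutes with the range of $\Psi_y$.
\end{proof}

\begin{lem}\label{lem6.4}
For each $z,z'\in C$, the elements of $\cl N\cap L^2(\cl N)$ which commute with
$B(z,z')$ have left supports with supremum $1$.
\end{lem}

\begin{proof}
Let $U$ be the stabilizer of $z'$. It is unimodular, and acts properly and
transitively on $S\setminus\{y\}$. So for any nonzero $\phi\ge0$ in
$C_c(S\setminus\{y\})$, a multiple $w$ of $\Phi_z(\phi)$ satisfies
$\int_U\beta_u(w)\,du=1$. If $w$ and $w'$ are positive elements with this property
and $a\in\cl C=\cl N^{\beta(U)}$, then
\[
\|aw^{1/2}\|_2^2=\int_U\|\beta_u(w')^{1/2}aw^{1/2}\|_2^2\,du=\|w'^{1/2}a\|_2^2.
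\]
Hence $\tr(a)=\Tr(w^{1/2}aw^{1/2})$ is a faithful normal trace on $\cl C$. It is
independent of $w$, and so $\alpha$-invariant. It satisfies
$\tr(\int_U\beta_u(x)\,du)=\Tr(x)$ for $x\ge0$. Therefore $\tr E_o(1_{\{z'<\lambda\}})$
is the volume of a horoball modulo $U$, which is a multiple of $\lambda^Q$. In
particular $\tr$ is semifinite.

Since $\Psi_y$ takes values in $\cl C$, Lemma \ref{lem2.2} applies to $(\cl C,\tr)$.
It shows that the elements
\[
\int_K\alpha_{\kappa a_k}\big(E_o(1_{\{z'<\lambda e^k\}})\big)\,d\kappa
\]
are bounded in $L^4(\cl C)$, independently of $k$. Take $z_0\in C$ with $z_0(o)=1$.
By (\ref{eq6.4}) and lower semicontinuity,
$\int_K\Phi^0_{\kappa z_0}(1_{\{\langle\cdot,z'\rangle<\lambda\}})\,d\kappa$ lies in
$L^4(\cl C)$. As $q_{\kappa z_0}\le1$, equations (\ref{eq6.5}) and (\ref{eq6.6}) show
that this element dominates $\mu((0,r])\,1_{(0,\lambda/r)}(\Theta(z'))$ for every $r$.
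So all the projections $1_{(0,\lambda)}(\Theta(z'))$ have finite trace in $\cl C$. The
elements $1_{(0,\lambda)}(\Theta(z'))w^{1/2}$, as $\lambda$ and $\phi$ vary, now have
the required properties.
\end{proof}

\begin{pro}\label{pro6.5}
The ranges of the maps $\Phi_z$, $z\in C$, commute with one another.
\end{pro}

\begin{proof}
Fix $z$, $z'$, $\theta\in\bb R$, $\phi\in L^\infty(C)$, and $Y$ in the Lie algebra of
$G$. Put $z_\vp=\exp(\vp Y)z$ and
\[
F_\vp=\Phi_{z_\vp}(\phi),\qquad U_\vp=B(z,z')^{i\theta/\vp},\qquad
V_\vp=\Psi_y(q_{z_\vp}/q_z)^{i\theta/\vp}.
\]
As $\vp\to0$, $V_\vp$ converges strongly to $V_0=\Psi_y(e^{i\theta p_Y})$, where $p_Y$
is the derivative of $\log q_{z_\vp}$ at $0$. Now $F_0$ commutes with $U_\vp$, and
$F_\vp$ commutes with $U_\vp V_\vp=B(z_\vp,z')^{i\theta/\vp}$. Thus
\[
V_\vp F_\vp V_\vp^*-F_0=U_\vp^*(F_\vp-F_0)U_\vp.
\]
If $\eta$ is one of the elements in Lemma \ref{lem6.4}, then $U_\vp\eta=\eta U_\vp$,
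and so
\[
\|(V_\vp F_\vp V_\vp^*-F_0)\eta\|_2=\|(F_\vp-F_0)\eta\|_2\to0.
\]
Hence $V_0$ commutes with $F_0$.

Let $\xi$ be the base point of $z$, and let $w\in C$ have base point $\xi'\ne\xi$. The
nonzero functional $Y\mapsto p_Y(w)$ vanishes on the Lie algebras of the stabilizers
of $z$ and $w$. Under the Killing form it is therefore a multiple of the generator of
translation along the geodesic $(\xi,\xi')$, and so it determines $\xi'$. Thus the
functions $p_Y$ generate $L^\infty(S)$, and the ranges of $\Phi_z$ and $\Psi_y$
commute. By (\ref{eq6.6}), the range of $\Phi_z$ commutes with every $B(z_1,z')$, and
these operators generate the range of $\Phi_{z_1}$.
\end{proof}

\begin{thm}\label{thm6.6}
There is a spectral measure $J$ on $G$, with values in $p\cl N_0p$, such that
\begin{equation}\label{eq6.7}
v_s\beta_h(J(\Omega))v_s^*=J(h\Omega s^{-1}),\qquad s\in\Gamma,\ h\in\Lambda.
\end{equation}
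\end{thm}

\begin{proof}
By Proposition \ref{pro6.5}, the $\Phi_z$ are given by $C$-valued random variables
$\varphi_z$ on a common measure space. If $z_1$ and $z_2$ have distinct base points,
then $\langle\varphi_{z_1},\varphi_{z_2}\rangle/\langle z_1,z_2\rangle$ is invariant
under $\beta$, and under $\alpha$ restricted to the stabilizer of the two base points.
By ergodicity it is a constant $c$, which does not depend on the pair because $G$ is
doubly transitive on $S$.

If $c=0$, then the $\varphi_z$ have a common base point, so
$B(z_1,z')B(z_2,z')^{-1}$ is independent of $z'$. By (\ref{eq6.6}), $\Psi_y$ is
independent of $y$, and so takes values in $p\cl Bp$. Composing with the trace gives
a $G$-invariant probability measure on $S$, which is absurd. Thus $c>0$.

Choose a countable dense subset of $C$ with distinct base points. Almost surely,
$z\mapsto c^{-1/2}\varphi_z$ preserves the pairing on this set. On base points it
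multiplies the visual metric $e^{-(\xi|\xi')_o}$ by a factor of the form
$j(\xi)j(\xi')$. Comparison with two fixed base points shows that $j$ is bounded above
and below. So this map extends to an embedding of $S$ which preserves cross ratios. By
(F6), there is a $G$-valued random variable $\gamma$ such that
$c^{-1/2}\varphi_z=r(z)\gamma z$. The scalars satisfy $r(z)r(z')=1$ for $z\ne z'$, and
so are all $1$. By continuity, $\varphi_z=c^{1/2}\gamma z$ for every $z$. Then
(\ref{eq6.3}) shows that $\alpha_g\beta_{g'}$ sends $\gamma$ to $g'^{-1}\gamma g$.

The algebra $\cl N$ is induced from the action of $\Gamma\times\Lambda$ on
$p\cl N_0p$, and so consists of functions on $G\times G$. For $\phi\in C_0(G)$, the
element $\phi(\gamma)$ has a norm continuous orbit, and is therefore a continuous
function. Evaluation at the identity gives a nonzero $*$-homomorphism
$C_0(G)\to p\cl N_0p$, whose spectral measure satisfies (\ref{eq6.7}). The projection
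$J(G)$ lies in $v(\Gamma)'\cap p\cl B_0p$, so it is $p$.
\end{proof}

\section{Embeddings into crossed products}\label{sec7}

We return to the setting of Definition \ref{defn2.1}. Thus $G$ is $PSp(n,1)$, $n\ge2$,
or $F_4^{-20}$, $\Gamma<G$ is a lattice, $\Lambda<G$ is discrete, and
$\cl M=\cl A\rtimes\Lambda$ for a trace preserving action on a tracial algebra.

\begin{thm}\label{thm7.1}
Let $p\in\cl M$ be a nonzero projection. A homomorphism
$v\colon\Gamma\to\cl U(p\cl Mp)$ is standard if and only if it is tempered. If such a
homomorphism exists, then $\Lambda$ is a lattice.
\end{thm}

\begin{proof}
Let $v$ be tempered. We first find a spectral measure $J$ in
$p\langle\cl M,e_{\cl A}\rangle p$ satisfying (\ref{eq6.7}). Direct summands of $v$ are
tempered, so by maximality it suffices to do this for one nonzero summand.

Let $\cl D$ be a masa in $v(\Gamma)'\cap p\cl Mp$. The first alternative in (F7) would
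give a $\Gamma$-invariant probability measure on $S$, so we obtain $\phi$ and $w$ as in
the second. The centre of $\cl D'\cap p\cl Mp$ commutes with $v(\Gamma)$, and hence
equals $\cl D$. So there are partial isometries $x_1,\dots,x_k$ in this algebra with
$x_i^*x_i\le ww^*$, for which $\sum x_ix_i^*$ is a nonzero projection of $\cl D$. Replace
$\cl A$ by $M_k(\cl A)$, and conjugate the corresponding summand of $v$ by the row
$(x_1w,\dots,x_kw)$. We may then assume that $\cl D=\cl D_0p$, where
$\cl D_0\subseteq\cl A$ is abelian and commutes with $v(\Gamma)$.

The algebra $\cl B_0=\cl D_0'\cap\cl M$ is graded, with $\cl Q=\cl B_0$. It contains
$v(\Gamma)$, and $v(\Gamma)'\cap p\cl B_0p=\cl D_0p$. Composing $\Psi$ with the trace
preserving expectation onto $\cl N_0$ gives an equivariant u.c.p.\ map into
$p\cl N_0p$. Disintegrate over the central subalgebra $\cl D_0$. Almost every nonzero
fibre satisfies the hypotheses of Section \ref{sec5}. Theorem \ref{thm6.6} and
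measurable selection now give $J$.

The range of $J(D)$ in $pL^2(\cl M)$ is a right $\cl A$-module, and so is isomorphic to
$q(L^2(\cl A)\otimes\ell^2)$ for some $q\in\cl A^\infty$. Its right translates by the
$u_h$ are the ranges of the $J(h^{-1}D)$, which are orthogonal and span $pL^2(\cl M)$.
So the isomorphism extends to an isomorphism of right $\cl M$-modules, that is, to a
partial isometry in $\cl M\ot B(\ell^2)$ from $p$ to $q$. We conjugate by it. For
$\Omega\subseteq D$, the projection $Z(\Omega)=J(\Lambda\Omega)$ commutes with the right
action of $\cl M$ and with $J(D)$, so it lies in $q\cl A^\infty q$. If $c(s,\cdot)=h$ on
$\Omega$, then $\Omega s^{-1}\subseteq h^{-1}D$, and $v_sZ(\Omega)$ maps the range of
$J(D)$ into its translate by $u_h$. This and (\ref{eq6.7}) prove (\ref{eq2.3}).

Conversely, (\ref{eq2.3}) shows that $J(h\Omega)=\beta_h(Z(\Omega)e_{\cl A})$, for
$\Omega\subseteq D$, defines a spectral measure satisfying (\ref{eq6.7}). Then
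$\Psi(f)=\int f(g^{-1}\xi)\,dJ(g)$ is equivariant, for any fixed $\xi\in S$.

Finally, the trace of $Z$ is a finite $\Gamma$-invariant measure on
$\Lambda\backslash G$. Averaging its translates over $\Gamma\backslash G$ gives a finite
$G$-invariant measure, so $\Lambda$ is a lattice.
\end{proof}

\begin{thm}\label{thm7.2}
Suppose that $\cl A$ is amenable, and let $\theta$ be a nonzero normal
$*$-homomorphism from $VN(\Gamma)$ into $M_n(\cl A\rtimes\Lambda)$. Then $\Lambda$ is a
lattice, and $s\mapsto\theta(u_s)$ is standard.
\end{thm}

\begin{proof}
We may assume that $n=1$. Put $p=\theta(1)$. The algebra
$p\langle\cl M,e_{\cl A}\rangle p$ is injective, so the restriction of $\theta$ to
$C_r^*(\Gamma)$ extends to a u.c.p.\ map from $C(S)\rtimes_r\Gamma$ into it. The $u_s$
lie in the multiplicative domain, so the restriction to $C(S)$ is equivariant. Theorem
\ref{thm7.1} applies.
\end{proof}

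For the next two results we use a consequence of Ratner's theorem, \cite{Rat}, applied
to the diagonal of $G\times G$ as in \cite{Fu}: if $\Lambda$ is a lattice, then an
ergodic $\Gamma$-invariant probability measure on $\Lambda\backslash G$ is either Haar
measure or carried by a finite orbit.

\begin{cor}\label{cor7.3}
Let $\Lambda$ act freely and ergodically on a probability space $Y$, preserving the
measure. Then $VN(\Gamma)$ embeds in an amplification of $L^\infty(Y)\rtimes\Lambda$ if
and only if $\Lambda$ is a lattice and either
\begin{itemize}
\item[(i)] a conjugate of $\Gamma$ is commensurable with $\Lambda$, or
\item[(ii)] some finite-to-one measure preserving extension of $Y$ has $G/\Gamma$ as a
quotient.
\end{itemize}
\end{cor}

\begin{proof}
Given an embedding, $J$ commutes with the centre $L^\infty(Y)$ of the basic
construction. The measure $\mathfrak m(\Omega\times Y')=\Tr(J(\Omega)1_{Y'})$ on
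$G\times Y$ is invariant under the diagonal action of $\Lambda$ and the right action of
$\Gamma$, and is finite on $D\times Y$. The basic construction is of type $I$, so the
conditional measures of $\mathfrak m$ over $Y$ are sums of unit point masses. If (i)
fails, then $\Gamma$ has no finite orbit on $\Lambda\backslash G$, and $\mathfrak m$
projects to a Haar measure on $G$. It is then finite on $(G/\Gamma)\times Y$, and
defines the extension required in (ii).

Conversely, in case (i) we induce from a common subgroup of finite index. In case (ii),
the crossed product of the extension embeds in an amplification of
$L^\infty(Y)\rtimes\Lambda$. It contains $L^\infty(G/\Gamma)\rtimes\Lambda$, which is
stably isomorphic to $L^\infty(\Lambda\backslash G)\rtimes\Gamma$.
\end{proof}

\begin{cor}\label{cor7.4}
Let $\cl M=L^\infty(Y)\rtimes\Gamma$ for a free ergodic probability measure preserving
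action, and let $\theta\colon VN(\Gamma)\to\cl M$ be a unital embedding. Then the
unitaries $\theta(u_s)$ normalize a Cartan masa of $\cl M$, and together with it they
generate $\cl M$.
\end{cor}

\begin{proof}
Here $\mathfrak m(D\times Y)=1$. Haar measure gives equal mass to left and right
fundamental domains for $\Gamma$. So does counting measure on a double coset of the
commensurator, by comparison of covolumes. Hence $(G/\Gamma)\times Y$ has mass $1$ and,
by ergodicity, almost every conditional measure of $\mathfrak m$ is counting measure on
a single coset $g\Gamma$.

As the multiplicities are all $1$, $Z$ and $L^\infty(Y)q$ generate a masa of
$q(L^\infty(Y)\ot B(\ell^2))q$. This is a Cartan masa of
$q(\cl M\ot B(\ell^2))q\cong\cl M$, and by (\ref{eq2.3}) it is normalized by the
$\theta(u_s)$. Its spectrum is $(D\times Y,\mathfrak m)$, where $(x,y)$ and $(x',y')$
are equivalent if $y'=hy$ for some $h$. In that case $hx$ and $x'$ lie in the same
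coset, so $x'=hxs^{-1}$ for some $s$. Thus the $\theta(u_s)$ generate the equivalence
relation.
\end{proof}

We end with the case of trivial coefficients. For embeddings of finite index it falls
under \cite{O1,O2}.

\begin{cor}\label{cor7.5}
Let $\theta\colon VN(\Gamma)\to pM_n(VN(\Lambda))p$ be a unital embedding. Then $\theta$
is equivalent to a finite direct sum of embeddings induced from homomorphisms
\[
s\longmapsto\varsigma(s)\otimes u_{gsg^{-1}},\qquad
s\in\Gamma_1=\Gamma\cap g^{-1}\Lambda g,
\]
where $\Gamma_1$ has finite index in $\Gamma$ and $\varsigma$ is a finite dimensional
unitary representation. In particular, every unital endomorphism of $VN(\Gamma)$ is an
automorphism, of the form $u_s\mapsto\chi(s)wu_{gsg^{-1}}w^*$ for a character $\chi$ and
a unitary $w$.
\end{cor}

\begin{proof}
Now $q$ is a projection of finite rank, so $Z$ is supported on finitely many finite
orbits. The stabilizer of $g\in D$ is $\Gamma\cap g^{-1}\Lambda g$, on which
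$c(s,g)=gsg^{-1}$, and (\ref{eq2.3}) gives the first assertion. For an endomorphism,
$q$ has rank one. Then $g\Gamma g^{-1}\subseteq\Gamma$, with equality since the
covolumes agree.
\end{proof}

\begin{rem}\label{rem7.6}
Suppose that $\Gamma$ is torsion free and cocompact, and let $a$ and $b$ be prime
elements. By Corollary \ref{cor7.5}, an endomorphism carries the strongly singular masa
of \cite{SS} generated by $a$ into that generated by $b$ only if an automorphism of
$\Gamma$ carries $a$ to $b^{\pm1}$. Indeed, if $wu_aw^*\in VN(\langle b\rangle)$, then
approximating $w$ by finite sums gives $x,y\in\Gamma$ with $xa^ky\in\langle b\rangle$ for
two values of $k$. This forces $xax^{-1}=b^{\pm1}$. $\hfill\square$
\end{rem}

\begin{rem}\label{rem7.7}
Our methods leave three problems untouched. They do not apply to homomorphisms which
are not tempered. Lemma \ref{lem6.1} requires the source and target to have the same
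volume growth, which excludes subgroups $\Lambda$ of a larger group $Sp(n',1)$.
Property (T) is essential in Section \ref{sec4}, so we obtain nothing for real or
complex hyperbolic lattices. $\hfill\square$
\end{rem}

\end{document}
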